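\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Cantor}{\{0,1\}^{\N}}
\newcommand{\Baire}{\N^{\N}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\range}{\operatorname{range}}
\newcommand{\Lim}{\operatorname{lim}}
\newcommand{\den}[1]{[\![#1]\!]}

\title{Compact advice and the Decomposability Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Decomposability Conjecture, which extends the Jayne-Rogers Theorem through the Borel hierarchy. The proof is in ZFC, and covers all countable levels and all absolute Souslin-$\mathfrak F$ metric domains, separable or not. For computable metric spaces it gives an algorithm that converts the preimage map of a function into a decomposition. The central step is a non-deterministic computation whose advice is a pair of forcing conditions.
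\end{abstract}

\section{Introduction}
A non-deterministic type-2 machine guesses a piece of advice, and then has unlimited time to refute it. When the function to be computed is single-valued, guesses from a compact space can be eliminated \cite{bbp}. Pauly and de Brecht \cite{pdb} used this to obtain a computable version of the theorem below. We will show that compact advice also accounts for all higher levels of the Borel hierarchy.

Borel classes are boldface throughout. We write $f^{-1}\Sigma^0_\alpha\subseteq\Sigma^0_\beta$ if preimages of $\Sigma^0_\alpha$-sets under $f$ are $\Sigma^0_\beta$-sets; for $\alpha=1$ we call $f$ \emph{$\Sigma^0_\beta$-measurable}. A metric space is \emph{absolute Souslin-$\mathfrak F$} if it results from applying the Souslin operation to closed subsets of its completion. For separable spaces this means being analytic.

\begin{theorem}[Jayne \& Rogers \cite{jr}]\label{theo:jr}
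Let $\bX$, $\bY$ be metric spaces with $\bX$ absolute Souslin-$\mathfrak F$. A function $f:\bX\to\bY$ satisfies $f^{-1}\Sigma^0_2\subseteq\Sigma^0_2$ if and only if $\bX$ is covered by countably many closed sets on each of which $f$ is continuous.
\end{theorem}

The \emph{Decomposability Conjecture} (Andretta \cite{andretta}, Motto Ros \cite{mottoros}, Pawlikowski and Sabok \cite{ps}) concerns analytic $\bX$, separable $\bY$ and $2\le m\le n<\omega$. It asserts that $f^{-1}\Sigma^0_m\subseteq\Sigma^0_n$ holds exactly when $\bX$ has a countable partition into $\Delta^0_n$-sets on each of which $f$ is $\Sigma^0_{n-m+1}$-measurable. A transfinite form was proposed by Gregoriades, Kihara and Ng \cite[Section 4]{gkn}.

The case $n=3$ was proved by Semmes \cite{semmes} for Baire space, and by Ding, Kihara, Semmes and Zhao \cite{dksz} for Polish domains. Kihara \cite{kihara} extended the uniform result of \cite{pdb} to $n<2m-1$, for spaces with transfinite dimension. For general $m,n$, Gregoriades, Kihara and Ng \cite{gkn} obtained $\Delta^0_{n+1}$ pieces, one level more than conjectured, and reduced the conjecture to $m=2$. Day and Marks \cite{dm} have announced a solution that assumes projective determinacy and uses an iterated priority argument (see also \cite{dght}); we know of no published account of it.

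We prove the conjecture in ZFC, at all countable levels, and for all spaces in the scope of Theorem \ref{theo:jr}.

\begin{theorem}\label{theo:full}
Let $\eta\ge1$ and $\beta\ge1+\eta$ be countable ordinals, and let $\bX$, $\bY$ be metric spaces with $\bX$ absolute Souslin-$\mathfrak F$. For $f:\bX\to\bY$ the following are equivalent:
\begin{enumerate}
\item $f^{-1}\Sigma^0_{1+\eta}\subseteq\Sigma^0_\beta$.
\item $\bX$ has a countable cover by $\Sigma^0_\beta$-sets $D_i$ such that each $f_{|D_i}$ is $\Sigma^0_{\gamma_i}$-measurable for some $\gamma_i\ge1$ with $\gamma_i+\eta\le\beta$.
\end{enumerate}
\end{theorem}

We call $f$ \emph{decomposable} if (2) holds. The cover can be refined to consist of $\Pi^0_\alpha$-sets with $\alpha<\beta$, and then to a partition into $\Delta^0_\beta$-sets. Thus $\eta=m-1$, $\beta=n$ gives the conjecture as stated above.

We first prove the computable version (Theorem \ref{theo:main}), which needs no Souslin hypothesis. Its case $\eta=1$, $\beta=2$ is the main theorem of \cite{pdb}. Section \ref{sec:weihrauch} deduces the Weihrauch degree of evaluation, as asked for in \cite{pdb}. Theorem \ref{theo:full} is derived in Section \ref{sec:classical} for separable spaces, and in Section \ref{sec:general} in general.

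Several ingredients are borrowed. Our forcing is a variant of Kumabe-Slaman forcing, and Lemmas \ref{lem:forcingtest} and \ref{lem:coding} adapt the compactness and coding arguments in the join theorem of Shore and Slaman \cite{ss}. It was Kihara \cite{kihara} who applied that theorem to decomposability. The use of Louveau's separation theorem to obtain Borel uniformity is from \cite{gkn}. The main new step is Proposition \ref{prop:certify}: two forcing conditions together certify the value $f(x)$, and this yields pieces of the conjectured complexity.

\section{The representations}\label{sec:rep}
Fix $\eta$ and $\beta$ as in Theorem \ref{theo:full}, and a numbering of the ordinals up to $\beta$. All effective notions are relative to an oracle for the order and addition of these ordinals. If $\beta$ is a computable ordinal, we choose the numbering so that no oracle is needed.

Let $\bH=[0,1]^\N$ be the Hilbert cube. A \emph{box} in $\bH$ or $\bH^\ell$ is a product of relatively open intervals with rational endpoints, almost all equal to $[0,1]$. We let $(V_n)_{n\in\N}$ list the boxes effectively, including the empty one. Every separable metric space embeds into $\bH$, and every computable metric space does so computably. Before Section \ref{sec:general}, $\bX$ and $\bY$ denote \emph{arbitrary} subspaces of $\bH$.

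We use the usual names of Borel sets (cf.\ Brattka \cite{brattka}), arranged so that every $a\in\Baire$ is a name. For $1<\alpha\le\beta$, let $\alpha[0],\alpha[1],\ldots$ effectively list each ordinal in $[1,\alpha)$ infinitely often.

\begin{definition}\label{def:borel}
Put $\den{a}_1=\bigcup_i V_{a(i)}$, and for $\alpha>1$ put
\[\den{\langle a_0,a_1,\ldots\rangle}_\alpha=\bigcup_i\bigl(\bH\setminus\den{a_i}_{\alpha[i]}\bigr).\]
In the space $\Sigma^0_\alpha(\bX)$, the sequence $a$ names $X\cap\den a_\alpha$. In $\Pi^0_\alpha(\bX)$ it names $X\setminus\den a_\alpha$.
\end{definition}

The relation $x\in\den a_\alpha$ is effectively $\Sigma^0_\alpha$ in $(a,x)$. Countable unions and finite intersections in $\Sigma^0_\alpha(\bX)$ are computable, as are the inclusions into higher classes. The same conventions apply to $\N$, $\Cantor$ and $\Baire$ with their usual bases.

\begin{definition}
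The space $\Sigma_{1+\eta,\beta}(\bX,\bY)$ consists of those $f:\bX\to\bY$ for which $f^{-1}:\Sigma^0_{1+\eta}(\bY)\to\Sigma^0_\beta(\bX)$ is well-defined and has a continuous realizer. A name of $f$ is a name of such a realizer.
\end{definition}

\begin{definition}\label{def:dec}
The space $\Dec_{\eta,\beta}(\bX,\bY)$ consists of the decomposable functions. A name of $f$ lists ordinals $\beta_i,\gamma_i\ge1$ with $\beta_i<\beta$ and $\gamma_i+\eta\le\beta$, and sets $D_i\in\Pi^0_{\beta_i}(\bX)$, $S_{i,n}\in\Sigma^0_{\gamma_i}(\bX)$, such that
\[X=\bigcup_iD_i\qquad\text{and}\qquad D_i\cap f^{-1}(V_n)=D_i\cap S_{i,n}\quad\text{for all }i,n.\]
\end{definition}

Providing $\Sigma^0_\beta$-preimages of $\Sigma^0_2$-sets is computably equivalent to providing $\Delta^0_\beta$-preimages of open sets. Hence for $\eta=1$, $\beta=2$ we recover the spaces $\Delta^0_2(\bX,\bY)$ and $\mathcal C^{\mathcal A-pw}(\bX,\bY)$ of \cite{pdb}.

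\section{Non-deterministic computation with compact advice}
We consider computations that guess a point of $\bH^\ell$, $\ell\ge1$, and may use $\Sigma^0_\alpha$-information about the input in order to reject it.

\begin{definition}
A \emph{$\Sigma^0_\alpha$-test} is a map $K$ from $X$ to the closed subsets of some $\bH^\ell$ of the form
\[K(x)=\bH^\ell\setminus\bigcup\{V_n\mid x\in S_n\},\qquad S_n\in\Sigma^0_\alpha(\bX).\]
It is named by $\ell$ and the sequence $(S_n)_{n\in\N}$.
\end{definition}

\begin{lemma}\label{lem:tests}
Let $K$, $K'$ be $\Sigma^0_\alpha$-tests. The following hold, with computable passage between names.
\begin{enumerate}
\item For open $O$, the set $\{x\mid K(x)\subseteq O\}$ is $\Sigma^0_\alpha$. In particular, $\{x\mid K(x)\neq\emptyset\}$ is $\Pi^0_\alpha$.
\item $K\times K'$, $K\cap K'$ (for equal $\ell$), $K\cap\overline V$ for a box $V$, and the images $\pi_jK$ under the projections $\pi_j:\bH^\ell\to\bH$ are $\Sigma^0_\alpha$-tests.
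\item The set $\{x\mid K(x)\text{ has at most one element}\}$ is $\Pi^0_{\alpha+1}$.
\end{enumerate}
\begin{proof}
(1) By compactness, the set is the union of $\bigcap_{n\in J}S_n$ over all finite $J$ with $O\cup\bigcup_{n\in J}V_n=\bH^\ell$. These $J$ can be enumerated.

(2) Only the projections need an argument. Reject the box $V$ if $K(x)$ misses $\pi_j^{-1}(\overline V)$, which is a $\Sigma^0_\alpha$-condition by (1).

(3) The condition says that for any two boxes with disjoint closures, $K(x)$ misses one of these closures. Now use (1).
\end{proof}
\end{lemma}

\section{Forcing with finitely many protected points}
A \emph{letter} is a pair $(V,\sigma)$ of a box $V\subseteq\bH$ and a label $\sigma\in\{0,1\}^*$. It \emph{avoids} a set $F\subseteq\bH$ if $\overline V\cap F=\emptyset$. For a finite word $p$ of letters, let $U(p)$ be the union of its boxes, and $\Av(p)$ the open set of points avoided by all its letters. Let $Z\cong\Baire$ be the space of infinite sequences of letters, and $[p]$ the cylinder given by $p$. Borel subsets of $Z$ always refer to this product topology.

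A \emph{condition} is a pair $(p,F)$ of a word $p$ and a finite set $F\subseteq\bH$. Its \emph{extensions} are the conditions $(pq,G)$ with $F\subseteq G$ and $F\subseteq\Av(q)$. Put
\[[p,F]=\{z\in[p]\mid\text{all letters of $z$ after $p$ avoid }F\}.\]
This set is non-empty, because the letters $(\emptyset,\sigma)$ avoid everything.

If $z\in[p,F]\cap[p',F']$ and $q$ is a sufficiently long prefix of $z$, then $(q,F\cup F')$ extends both conditions and $z\in[q,F\cup F']$. So the sets $[p,F]$ form a base of a topology $\tau$ finer than the product topology, and every non-empty $\tau$-open subset of $[p,F]$ contains the basic set of some extension of $(p,F)$. Along a chain of extensions with growing words, the union of the words lies in all the corresponding basic sets. Hence $(Z,\tau)$ is a Baire space. Every Borel set has the Baire property in it.

We say that $(p,F)$ \emph{forces} a Borel set $B$, written $(p,F)\Vdash B$, if $[p,F]\setminus B$ is $\tau$-meager. This is inherited by extensions, and no condition forces $\emptyset$. The Baire property gives
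\begin{equation}\label{eq:neg}
(p,F)\Vdash Z\setminus\bigcup_iB_i\iff\text{no extension of $(p,F)$ forces any }B_i.
\end{equation}
A word $p$ \emph{supports} $B$ if $(p,F)\Vdash B$ for some $F$. Using the letters $(\emptyset,\sigma)$, we see that $(p,F)\Vdash[s]$ holds exactly if $s$ is a prefix of $p$.

We let a tuple stand for its set of entries, and put $K(B,p,\ell)=\{F\in\bH^\ell\mid(p,F)\Vdash B\}$. Then
\begin{equation}\label{eq:K}
K\Bigl(Z\setminus\bigcup_iB_i,\,p,\,\ell\Bigr)=\bH^\ell\setminus\bigcup\{\Av(q)^\ell\mid pq\text{ supports some }B_i\}.
\end{equation}
Indeed, if an extension $(pq,G)$ of $(p,F)$ forces $B_i$, then $F\subseteq\Av(q)$ and $pq$ supports $B_i$. Conversely, if $F\subseteq\Av(q)$ and $(pq,G)\Vdash B_i$, then $(pq,F\cup G)$ extends $(p,F)$ and forces $B_i$.

\begin{definition}
A \emph{grounded family} is a sequence $(B_k)_{k\in\N}$ of subsets of $Z$ together with a well-founded relation $\prec$ on $\N$, such that each $B_k$ either is specified as a cylinder, or else satisfies $B_k=Z\setminus\bigcup_{j\prec k}B_j$. In the second case we call $k$ \emph{compound}. The family is described by $\prec$ and the specifications of the cylinders. Its \emph{table} is the set $\{(k,p)\mid p\text{ supports }B_k\}$.
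\end{definition}

Any countably many Borel sets occur in a common grounded family.

\begin{definition}
Fix a grounded family $(B_k)$. A subset of $X\times Z$ has \emph{rank} $0$ if it is given as $U\times B_k$ with $U$ open in $\bX$. It has \emph{rank} $\alpha\ge1$ if it is given as the complement of a countable union of sets of smaller rank. A ranked set always comes with such a description. The countably many ranked sets that occur hereditarily in a description are its \emph{constituents}.
\end{definition}

We write $P_x=\{z\mid(x,z)\in P\}$.

\begin{lemma}\label{lem:forcingtest}
If $P$ has rank $\alpha\ge1$, then $x\mapsto K(P_x,p,\ell)$ is a $\Sigma^0_\alpha$-test. It can be computed from $p$, $\ell$, the description of $P$ and the table.
\begin{proof}
We use effective transfinite recursion. Let $P$ be the complement of $\bigcup_iQ_i$, where $Q_i$ has rank $\alpha_i<\alpha$. By (\ref{eq:K}) it suffices to obtain
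\[E_{i,q}=\{x\mid q\text{ supports }(Q_i)_x\}\]
as a $\Sigma^0_\alpha$-set. If $Q_i=U\times B_k$ has rank $0$, then $E_{i,q}$ is $U$ or $\emptyset$, and the table tells us which. Otherwise
\[E_{i,q}=\bigcup_{\ell'\ge1}\{x\mid K((Q_i)_x,q,\ell')\ne\emptyset\}.\]
By the induction hypothesis and Lemma \ref{lem:tests} (1), this is a countable union of $\Pi^0_{\alpha_i}$-sets.
\end{proof}
\end{lemma}

\section{The main result}
We will ask for the preimages of two families of sets. For $z\in Z$, let $U^z_\sigma$ be the union of the boxes occurring in $z$ with label $\sigma$. The first family consists of the closed sets
\[C_z=\bH\setminus\bigcup_\sigma U^z_\sigma.\]
For the second, fix a set $W\in\Sigma^0_{1+\eta}(\Cantor)$ that has a computable name and is not $\Pi^0_{1+\eta}$, such as the standard universal set. Define $W_z\subseteq\bH$ by substituting $U^z_\sigma$ for each basic open set $\sigma\Cantor$ in this name. By induction on names,
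\begin{equation}\label{eq:W}
\text{if $\{\sigma\mid y\in U^z_\sigma\}$ is the set of prefixes of $t\in\Cantor$, then}\quad y\in W_z\iff t\in W.
\end{equation}
As $\eta\ge1$, both $C_z$ and $W_z$ can be computed from $z$ as elements of $\Sigma^0_{1+\eta}(\bH)$.

\begin{definition}
A \emph{presentation} of $f:\bX\to\bY$ consists of the description of a grounded family, its table, and descriptions of
\[R=\{(x,z)\mid f(x)\in C_z\}\qquad\text{and}\qquad R'=\{(x,z)\mid f(x)\in W_z\}\]
as countable unions of sets with ranks in $[1,\beta)$. We code it by an element of $\Baire$.
\end{definition}

\begin{lemma}\label{lem:present}
If $f^{-1}:\Sigma^0_{1+\eta}(\bY)\to\Sigma^0_\beta(\bX)$ has a Borel realizer, then $f$ has a presentation. From a continuous realizer one can compute a presentation.
\begin{proof}
Each of $R$, $R'$ has the form $\{(x,z)\mid x\in\den{v(z)}_\alpha\}$ with $\alpha=\beta$ and $v:Z\to\Baire$ Borel. For $\alpha>1$, a set of this form is the union of the complements of sets of the same form at the levels $\alpha[i]$. For $\alpha=1$, it is the union of the rectangles
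\[(X\cap V_n)\times\{z\mid n\in\range v(z)\}.\]
Unfolding the two definitions in this way produces countably many Borel subsets of $Z$, which we place in a grounded family. For a continuous realizer these subsets are given as open sets. We then split them into cylinders and use the family of all cylinders, whose table is decidable.
\end{proof}
\end{lemma}

From $R$ we obtain non-deterministic algorithms for $f$ that never accept a wrong value.

\begin{proposition}\label{prop:certify}
From a presentation of $f$ one can compute ordinals $\beta_i<\beta$ and $\Sigma^0_{\beta_i}$-tests $L_i$ such that $\bigcup_{i\in\N}L_i(x)=\{f(x)\}$ for all $x\in X$.
\begin{proof}
Let $R=\bigcup\mathcal P$ be the given countable union. For $x\in X$ and $y=f(x)$ we make two observations.
\begin{enumerate}
\item[(a)] If $P\in\mathcal P$ and $(p,F)\Vdash P_x$, then $y\in F$ and $y\notin U(p)$.
\item[(b)] If $y\notin U(p)$, then some extension of $(p,\{y\})$ forces $P_x$ for some $P\in\mathcal P$.
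\end{enumerate}
For (a), note that $y\in U(p)$ would make $[p,F]$ disjoint from $R_x\supseteq P_x$. If $y\notin F$, we could append a letter that avoids $F$ and whose box contains $y$, which gives the same contradiction for an extension. For (b), note that $[p,\{y\}]\subseteq R_x$ and apply (\ref{eq:neg}).

The discrete advice of the algorithm consists of $P,P'\in\mathcal P$, words $p,p'$, numbers $\ell,\ell'\ge1$, and a box $V\subseteq\bH^\ell$ with
\[\overline V\subseteq\bH\times U(p')^{\ell-1}.\]
Such data can be enumerated. For each choice put
\[L(x)=\pi_1\Bigl(\bigl(K(P_x,p,\ell)\cap\overline V\bigr)\times K(P'_x,p',\ell')\Bigr)\subseteq\bH.\]
Thus we guess tuples $F\in\overline V$ and $F'$, test that $(p,F)\Vdash P_x$ and $(p',F')\Vdash P'_x$, and output the first entry of $F$. By Lemmas \ref{lem:tests} and \ref{lem:forcingtest}, $L$ is a $\Sigma^0_\alpha$-test, where $\alpha<\beta$ is the larger of the ranks of $P$ and $P'$.

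Suppose that $F$, $F'$ are accepted. By (a) for the first condition, $y$ is an entry of $F$. By (a) for the second condition, $y\notin U(p')$. All entries of $F$ after the first lie in $U(p')$, so the first entry is $y$. Hence $L(x)\subseteq\{y\}$.

It remains to find an accepted guess. By (b) for the empty word, there are $P\in\mathcal P$ and $(p,F)\Vdash P_x$. By (a) we can list $F$ without repetitions as $(y,y_2,\ldots,y_\ell)$. Choose a word $q$ such that $U(q)$ contains $y_2,\ldots,y_\ell$ but not $y$. By (b), an extension $(p',F')$ of $(q,\{y\})$ forces $P'_x$ for some $P'\in\mathcal P$. The tuple $F$ lies in the open set $\bH\times U(p')^{\ell-1}$, hence in a box $V$ whose closure is contained in this set. For these data, $L(x)=\{y\}$.
\end{proof}
\end{proposition}

This suffices for $\eta=1$. For larger $\eta$ we use $R'$ to lower the level of measurability. Say that a Borel set $B\subseteq Z$ \emph{traps} $y\in\bH$ if there is a word $p$ supporting $B$ such that every $F$ with $(p,F)\Vdash B$ contains $y$. Cylinders and the empty set trap no point.

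\begin{lemma}\label{lem:coding}
Let $(A_k)_{k\in\N}$ be a grounded family, and define $\chi:Z\to\Cantor$ by $\chi(z)(k)=1$ iff $z\in A_k$. Let $y\in\bH$. If $\{z\mid y\in W_z\}=\chi^{-1}(W')$ for some $W'\in\Pi^0_{1+\eta}(\Cantor)$, then some $A_k$ traps $y$.
\begin{proof}
Assume that no $A_k$ traps $y$. For compound $k$, a condition \emph{settles} $k$ if it forces $A_k$ or forces some $A_j$ with $j\prec k$. If $A_k$ is specified as $[s]$, a condition settles $k$ if its word is at least as long as $s$.

We claim that for every $k$, every $(p,F)$ with $y\notin F$ has an extension $(pq,G)$ that settles $k$ and satisfies $y\in\Av(q)$ and $y\notin G$. For cylinders, append letters with empty boxes. For compound $k$, by (\ref{eq:neg}) some extension $(pq,G')$ of $(p,F\cup\{y\})$ forces a set $A$ that is $A_k$ or an $A_j$ with $j\prec k$. Since $A$ does not trap $y$, we have $(pq,G'')\Vdash A$ for some $G''\not\ni y$. Take $G=F\cup G''$.

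Given $t\in\Cantor$, build a chain of conditions as follows, starting with the empty word and the empty set. At stage $k$, first settle $k$ by the claim. Then append a letter $(V,t{\upharpoonright}k)$ that avoids the current finite set and has $y\in V$. This is possible because $y$ never enters the finite set. We fix all choices so that the construction up to stage $k$ depends only on $t{\upharpoonright}k$. Let $z_t$ be the union of the words. The labels of the boxes containing $y$ in $z_t$ are exactly the prefixes of $t$. So by (\ref{eq:W}),
\[t\in W\iff y\in W_{z_t}\iff\chi(z_t)\in W'.\]

We show by induction along $\prec$ that the following are equivalent: $z_t\in A_k$; some condition of the chain forces $A_k$; the condition of stage $k$ forces $A_k$. This is clear for cylinders, so let $k$ be compound. If the condition of stage $k$ forces $A_k$, then no condition of the chain forces an $A_j$ with $j\prec k$. Hence $z_t$ lies in no such $A_j$, and $z_t\in A_k$. Otherwise the condition of stage $k$ forces some such $A_j$. Then $z_t\in A_j$, so $z_t\notin A_k$, and no condition of the chain forces $A_k$.

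Consequently $\chi(z_t)(k)$ depends only on $t{\upharpoonright}k$. So $W$ is a continuous preimage of $W'$, although $W$ is not $\Pi^0_{1+\eta}$.
\end{proof}
\end{lemma}

\begin{proposition}\label{prop:candidates}
From a presentation of $f$ one can compute ordinals $\gamma_j$ with $\gamma_j+\eta\le\beta$ and $\Sigma^0_{\gamma_j}$-tests $M_j$, such that for every $x\in X$ there is $j$ with $M_j(x)=\{f(x)\}$.
\begin{proof}
Let $\delta$ be least with $\delta+\eta>\beta$. Then $2\le\delta\le\beta$, and $\beta=\delta+\zeta$ with $\zeta<\eta$. Let $(B_k)$ be the grounded family of the presentation. Let $\mathcal Q$ consist of the constituents of $R'$ with ranks in $[1,\delta)$, and of the sets $X\times B_k$ for compound $k$. The latter have rank $1$, as complements of $\bigcup_{j\prec k}X\times B_j$. We let $(M_j)$ list all tests
\[x\mapsto\pi_i\bigl(K(Q_x,p,\ell)\cap\overline V\bigr),\]
where $Q\in\mathcal Q$, $p$ is a word, $1\le i\le\ell$ and $V\subseteq\bH^\ell$ is a box. By Lemmas \ref{lem:tests} and \ref{lem:forcingtest}, we may take $\gamma_j<\delta$ to be the rank of $Q$.

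Fix $x$, and put $y=f(x)$. Sections of sets of rank $0$ are empty or of the form $B_k$. So the sets $B_k$, the sets $Z$ and $\emptyset$, and the sections $Q_x$ for $Q\in\mathcal Q$ can be arranged as a grounded family. Let $\chi$ be the associated map from Lemma \ref{lem:coding}.

If a constituent $P$ of $R'$ has rank below $\delta$, then $P_x$ is the $\chi$-preimage of a clopen set. By induction on $\nu$, if $P$ has rank $\delta+\nu$, then $P_x$ is the $\chi$-preimage of a $\Pi^0_{1+\nu}$-set. Hence $R'_x=\{z\mid y\in W_z\}$ is the $\chi$-preimage of a set in $\Sigma^0_{1+\zeta}\subseteq\Pi^0_{1+\eta}$. By Lemma \ref{lem:coding}, a member of the family traps $y$. It is neither a cylinder nor empty, so it is $Q_x$ for some $Q\in\mathcal Q$.

Thus some $K=K(Q_x,p,\ell)$ is non-empty and is the union of the finitely many closed sets $\{F\in K\mid\pi_i(F)=y\}$. One of them has non-empty interior relative to $K$. For this $i$ and a suitable box $V$, we get $\pi_i(K\cap\overline V)=\{y\}$.
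\end{proof}
\end{proposition}

\begin{theorem}\label{theo:core}
From a presentation of $f:\bX\to\bY$ one can compute $f\in\Dec_{\eta,\beta}(\bX,\bY)$.
\begin{proof}
Take $L_i$, $\beta_i$ and $M_j$, $\gamma_j$ from Propositions \ref{prop:certify} and \ref{prop:candidates}. All names below are provided by Lemma \ref{lem:tests}.

If $\eta=1$, use the $\Pi^0_{\beta_i}$-sets $D_i=\{x\mid L_i(x)\ne\emptyset\}$, which cover $X$. On $D_i$ we have $f(x)\in V_n$ iff $L_i(x)\subseteq V_n$. This is a $\Sigma^0_{\beta_i}$-condition, and $\beta_i+1\le\beta$.

If $\eta\ge2$, use the sets
\[D_{i,j}=\{x\mid L_i(x)\cap M_j(x)\ne\emptyset\text{ and $M_j(x)$ has at most one element}\}.\]
They cover $X$. The set $D_{i,j}$ is $\Pi^0_\alpha$ for $\alpha=\max\{\beta_i,\gamma_j+1\}$, and $\alpha<\beta$ because $\gamma_j+1<\gamma_j+\eta\le\beta$. On $D_{i,j}$ we have $M_j(x)=\{f(x)\}$. So there, $f(x)\in V_n$ is equivalent to the $\Sigma^0_{\gamma_j}$-condition $M_j(x)\subseteq V_n$.
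\end{proof}
\end{theorem}

\begin{theorem}\label{theo:main}
Let $\bX$, $\bY$ be computable metric spaces, or any subspaces of $\bH$. The identity is well-defined and computable in both directions between $\Sigma_{1+\eta,\beta}(\bX,\bY)$ and $\Dec_{\eta,\beta}(\bX,\bY)$.
\begin{proof}
Lemma \ref{lem:present} and Theorem \ref{theo:core} give one direction. For the other, let a name as in Definition \ref{def:dec} be given. By recursion on $\nu\le\eta$, substituting $S_{i,n}$ for $V_n$ turns a $\Sigma^0_{1+\nu}$-name of a set $A$ into a $\Sigma^0_{\gamma_i+\nu}$-name of a set $A^i$ with $D_i\cap A^i=D_i\cap f^{-1}(A)$. For $\nu=\eta$ we obtain $f^{-1}(A)=\bigcup_i(D_i\cap A^i)\in\Sigma^0_\beta(\bX)$.
\end{proof}
\end{theorem}

\begin{corollary}
Let $2\le m\le n<\omega$, and let $f$ be a function between computable metric spaces. Then $f^{-1}:\Sigma^0_m(\bY)\to\Sigma^0_n(\bX)$ is computable if and only if $X$ is covered by a computable sequence of $\Pi^0_{n-1}$-sets on which $f$ is uniformly effectively $\Sigma^0_{n-m+1}$-measurable.
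\end{corollary}

\section{Weihrauch reducibility and evaluation}\label{sec:weihrauch}
We refer to \cite{bgp} for Weihrauch reducibility $\le_{\mathrm W}$. Let $\Pi^0_kC_\N$ be the problem of finding an element of a non-empty set $A\in\Pi^0_k(\N)$. Let $\Lim^{[k]}$ be the $k$-fold composition of the limit map on $\Baire$, which is equivalent to the $k$-th Turing jump; $\Lim^{[0]}$ is the identity.

\begin{corollary}
For $2\le m\le n<\omega$, the map $\textsc{Eval}:\Sigma_{m,n}(\bX,\bY)\times\bX\to\bY$ satisfies
\[\textsc{Eval}\le_{\mathrm W}\Pi^0_{n-1}C_\N\times\Lim^{[n-m]}.\]
For $\bX=\bY=\Baire$ the two sides are equivalent.
\begin{proof}
Given $(f,x)$, compute a decomposition of $f$ by Theorem \ref{theo:main}. The first factor finds an element $i$ of the $\Pi^0_{n-1}$-set $\{i\mid x\in D_i\}$. The second factor provides an enumeration of the $\Sigma^0_{n-m+1}$-set $\{(i,j)\mid x\in S_{i,j}\}$. Together they enumerate the boxes containing $f(x)$.

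Conversely, given an instance $(A,a)$ of the product, let $b=\Lim^{[n-m]}(a)$ and $y=(\min A)^\frown b$. For $S\in\Sigma^0_m(\Baire)$, we have $y\in S$ iff there is $i$ with $i=\min A$ and $i^\frown b\in S$. This is effectively $\Sigma^0_n$ in $a$ and the names of $A$ and $S$. So we can compute the constant function with value $y$ as an element of $\Sigma_{m,n}(\Baire,\Baire)$. Evaluating it anywhere solves the instance.
\end{proof}
\end{corollary}

The case $m=2$ classifies evaluation of $\Delta^0_n$-measurable functions, the problem raised in the last section of \cite{pdb}. For $m=n$, compare the characterization drawn from \cite{pdb,kihara} in \cite{bgp}.

\section{Computable vs.\ classical decomposability}\label{sec:classical}
The classical hypothesis provides no realizer for $f^{-1}$. Lemma \ref{lem:present} and Theorems \ref{theo:core} and \ref{theo:main} show how much uniformity is needed on an arbitrary separable domain.

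\begin{corollary}
For arbitrary $\bX,\bY\subseteq\bH$, a function $f:\bX\to\bY$ is decomposable if and only if $f^{-1}:\Sigma^0_{1+\eta}(\bY)\to\Sigma^0_\beta(\bX)$ has a Borel realizer, if and only if it has a continuous realizer.
\end{corollary}

On analytic domains, Borel realizers come from Louveau's theorem, as in \cite{gkn}. We give the argument with an effective bound, which is needed in the next section. The classes $\Sigma^1_1$, $\Pi^1_1$, $\Delta^1_1$ are lightface.

\begin{fact}[Louveau \cite{louveau}]\label{fact:louveau}
Let $r\in\Baire$. If two $\Sigma^1_1(r)$ subsets of $\bH$ are separated by a $\Sigma^0_\beta$-set, then they are separated by a $\Sigma^0_\beta$-set with a $\Delta^1_1(r)$ name.
\end{fact}

\begin{fact}[{$\Delta$-selection \cite[4D.6]{moschovakis}}]\label{fact:selection}
For every $\Pi^1_1$ relation $N\subseteq\Baire\times\Baire$ there is a partial function $u$ such that $u(a)$ is defined and $N(a,u(a))$ holds whenever $N(a,b)$ holds for some $b\in\Delta^1_1(a)$, and such that the preimages of cylinders under $u$ are uniformly $\Pi^1_1$. If $u$ is total, it is $\Delta^1_1$. The statement relativizes.
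\end{fact}

\begin{theorem}\label{theo:analytic}
Let $f:\bX\to\bY$ satisfy $f^{-1}\Sigma^0_{1+\eta}\subseteq\Sigma^0_\beta$, and let its graph $\Gamma$ be a $\Sigma^1_1(r)$ subset of $\bH^2$. Then $f$ has a $\Delta^1_1(r)$ name in $\Dec_{\eta,\beta}(\bX,\bY)$.
\begin{proof}
Let $N(a,b)$ say that $y\in\den a_{1+\eta}\Leftrightarrow x\in\den b_\beta$ for all $(x,y)\in\Gamma$. This relation is $\Pi^1_1(r)$. For each $a$, the preimages of $\den a_{1+\eta}$ and of its complement are $\Sigma^1_1(r,a)$, and by hypothesis a $\Sigma^0_\beta$-set separates them. So Facts \ref{fact:louveau} and \ref{fact:selection} give a $\Delta^1_1(r)$ realizer of $f^{-1}$.

The subsets of $Z$ arising in the proof of Lemma \ref{lem:present} are then uniformly $\Delta^1_1(r)$. By the Souslin-Kleene Theorem \cite[Section 7B]{moschovakis} they have uniformly $r$-computable Borel codes. They therefore occur, at $r$-computable positions, in a grounded family with an $r$-computable description.

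Let $\Omega$ be the table of this family. Its rows for cylinders are decidable. For compound $k$, (\ref{eq:K}) and compactness show that $(k,p)\in\Omega$ holds iff there is $\ell$ such that $\bH^\ell$ is not covered by finitely many sets $\Av(q)^\ell$ with $(j,pq)\in\Omega$ for some $j\prec k$. As $\prec$ is well-founded, $\Omega$ is the unique solution of a condition arithmetical in $r$. Hence $\Omega$ is $\Delta^1_1(r)$. Thus $f$ has a $\Delta^1_1(r)$ presentation, and Theorem \ref{theo:core} applies.
\end{proof}
\end{theorem}

A Borel function on an analytic space has an analytic graph. Together with Theorem \ref{theo:main}, this yields:

\begin{corollary}
Theorem \ref{theo:full} holds for separable $\bX$, $\bY$. In particular, the Decomposability Conjecture is true. Moreover, for analytic $\bX$ the space $\Sigma_{1+\eta,\beta}(\bX,\bY)$ contains every $f$ with $f^{-1}\Sigma^0_{1+\eta}\subseteq\Sigma^0_\beta$.
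\end{corollary}

The last statement answers, for $2\le1+\eta\le\beta$, the question of Kihara \cite{kihara} whether preimages can always be found continuously. Note that Theorem \ref{theo:jr} has not been used.

\section{Generalizing the main result to non-separable spaces}\label{sec:general}
Now let $\bX\neq\emptyset$ be any absolute Souslin-$\mathfrak F$ metric space, $\bY$ any metric space, and let $f:\bX\to\bY$ satisfy $f^{-1}\Sigma^0_{1+\eta}\subseteq\Sigma^0_\beta$. We may assume that $\bY$ is complete and that both metrics are bounded by $1$. Let $\widehat X$ be the completion of $X$, give $\widehat X\times Y$ the maximum metric, and put $g(x)=(x,f(x))$. We will decompose the separable parts of $f$ in a continuous way, and then assemble the results.

\begin{fact}[Hansell \cite{hansell}]\label{fact:hansell}
For a Borel measurable map from an absolute Souslin-$\mathfrak F$ metric space into a metric space, there is a $\sigma$-discrete family of subsets of the domain such that the preimage of every open set is a union of members of this family.
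\end{fact}

\begin{lemma}\label{lem:local}
There are open sets $O_n\subseteq X$ and locally constant maps $\varphi_n:O_n\to X$, $n\in\N$, such that every $g(x)$ lies in the closure of $\{g(\varphi_n(x))\mid n\in\N,\ x\in O_n\}$.
\begin{proof}
Intersect the sets from Fact \ref{fact:hansell} with the members of a $\sigma$-discrete base of $\bX$. This gives discrete families $\mathcal E_n$ of non-empty sets, such that every $x$ lies in sets $E\in\bigcup_n\mathcal E_n$ with $g[E]$ of arbitrarily small diameter. As $\bX$ is metric, the members $E$ of $\mathcal E_n$ have pairwise disjoint open neighbourhoods. Let $O_n$ be their union. On the neighbourhood of $E$, let $\varphi_n$ be constant with a value in $E$.
\end{proof}
\end{lemma}

Let $I$ be the set $X$ with the discrete topology. For $e\in I^\N$ put
\[X_e=\bigl\{x\in X\mid g(x)\in\overline{\{g(e_k)\mid k\in\N\}}\bigr\},\qquad a_e(x)=(d(x,e_k))_k,\qquad b_e(y)=(d(y,f(e_k)))_k.\]
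The map $a_e$ embeds $X_e$ homeomorphically into $\bH$, and $b_e:\bY\to\bH$ is continuous. So the function $f_e:a_e[X_e]\to\bH$ defined by $f_e(a_e(x))=b_e(f(x))$ for $x\in X_e$ satisfies $f_e^{-1}\Sigma^0_{1+\eta}\subseteq\Sigma^0_\beta$.

\begin{lemma}\label{lem:continuous}
There are continuous maps $h:I^\N\to I^\N$ and $c:I^\N\to\Baire$ such that, for all $e$, $\range(e)\subseteq\range(h(e))$ and $c(e)$ names a decomposition of $f_{h(e)}$.
\begin{proof}
The complement of the graph $g[X]$ in $X\times Y$ is the union of the sets $f^{-1}(Y\setminus\overline V)\times V$, where $V$ ranges over a $\sigma$-discrete base of $\bY$. Discrete unions of $\Sigma^0_\beta$-sets are $\Sigma^0_\beta$ (Montgomery \cite{montgomery}). So $g[X]$ is Borel in $X\times Y$, and hence
\[g[X]=\bigcup_{t\in\Baire}\bigcap_nA_{t\upharpoonright n}\]
for suitable closed sets $A_s\subseteq\widehat X\times Y$.

Fix a name for each real number, and let $r(e)\in\Baire$ collect the names of all $d(e_j,e_k)$, $d(f(e_j),f(e_k))$ and $d(g(e_k),A_s)$, where $d(\cdot,\emptyset)=1$. Since $I$ is discrete, $r$ is continuous. A pair $(a,b)$ lies on the graph of $f_e$ iff there are $t,k\in\Baire$ such that
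\begin{itemize}
\item the sequence $(g(e_{k(j)}))_j$ is Cauchy,
\item for each $n$, its distance to $A_{t\upharpoonright n}$ tends to $0$, and
\item $\bigl(a_e(e_{k(j)}),b_e(f(e_{k(j)}))\bigr)$ converges to $(a,b)$.
\end{itemize}
This has the form $G(r(e),a,b)$ for a $\Sigma^1_1$ relation $G$ independent of $e$.

Let $N(r,v)$ say that $v$ lists ordinals $\beta_i,\gamma_i$ and subsets $D_i$, $S_{i,n}$ of $\bH$ of the kind required in Definition \ref{def:dec}, and that $G(r,a,b)$ always implies
\[a\in\bigcup_iD_i\qquad\text{and}\qquad\forall i,n\ \bigl(a\in D_i\Rightarrow(a\in S_{i,n}\Leftrightarrow b\in V_n)\bigr).\]
The relation $N$ is $\Pi^1_1$. By Theorem \ref{theo:analytic}, each $r(e)$ has a witness $v\in\Delta^1_1(r(e))$. Take $u$ from Fact \ref{fact:selection}, so that $u(r(e))$ names a decomposition of $f_e$.

Preimages of cylinders under $u\circ r$ are complements of Souslin-$\mathfrak F$ sets in $I^\N$, and so have the Baire property \cite[29.14]{kechris}. Hence there are dense open sets $\mathcal G_k\subseteq I^\N$ such that the restriction of $u\circ r$ to $\bigcap_k\mathcal G_k$ is continuous \cite[8.38]{kechris}. Build $h(e)$ in stages. At stage $k$ append $e_k$, and then extend the word, by a fixed rule, so that its cylinder lies in $\mathcal G_k$. The map $h$ is continuous with values in $\bigcap_k\mathcal G_k$. Put $c=u\circ r\circ h$.
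\end{proof}
\end{lemma}

The points $\varphi_n(x)$ need not admit an enumeration that is continuous in $x$. We therefore pass to the space
\[T=\{(x,t)\in X\times\Baire\mid\range(t)=\{n\mid x\in O_n\}\},\]
with projection $\pi:T\to X$.

\begin{lemma}\label{lem:up}
The function $f\circ\pi:T\to\bY$ is decomposable.
\begin{proof}
For $w=(x,t)\in T$, let $e^w$ and $c^w$ be the values of $h$ and $c$ at $(\varphi_{t(k)}(x))_k\in I^\N$. Put $a^w=a_{e^w}(x)$. All three depend continuously on $w$, and $x\in X_{e^w}$ by Lemma \ref{lem:local}.

For $i\in\N$ and $\alpha,\gamma\ge1$ with $\alpha<\beta$ and $\gamma+\eta\le\beta$, let $T_{i,\alpha,\gamma}$ be the set of those $w$ for which the $i$-th piece named by $c^w$ has $(\beta_i,\gamma_i)=(\alpha,\gamma)$ and contains $a^w$. These countably many sets cover $T$. Since membership in a named set has the level of that set, jointly in the name and the point, $T_{i,\alpha,\gamma}$ is $\Pi^0_\alpha$. For the same reason, the map
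\[w\mapsto f_{e^w}(a^w)=\bigl(d(f(x),f(e^w_k))\bigr)_k\]
is $\Sigma^0_\gamma$-measurable on $T_{i,\alpha,\gamma}$.

Let $V\subseteq Y$ be open. Then $f(x)\in V$ iff there are $k$ and a rational $\varepsilon>0$ such that the open $\varepsilon$-ball around $f(e^w_k)$ lies in $V$ and $d(f(x),f(e^w_k))<\varepsilon$. The first condition is clopen in $w$, and the second is $\Sigma^0_\gamma$ on $T_{i,\alpha,\gamma}$. So $f\circ\pi$ is $\Sigma^0_\gamma$-measurable on this set.
\end{proof}
\end{lemma}

To return to $\bX$ we use the category transform of Montgomery \cite{montgomery} and Vaught \cite{vaught}.

\begin{lemma}\label{lem:down}
If $f\circ\pi$ is decomposable, then so is $f$.
\begin{proof}
Each fibre $T_x$ is a non-empty $G_\delta$ subset of $\Baire$, and hence Polish. For $s\in\N^*$, the set
\[O^s=\{x\mid T_x\cap[s]\ne\emptyset\}=\bigcap_{k<|s|}O_{s(k)}\]
is open, so $\pi$ is an open map. For Borel $S\subseteq T$, let $S^{\triangle s}$ be the set of those $x$ for which $S_x\cap[s]$ is non-meager in $T_x$.

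If $S$ is $\Sigma^0_\alpha$, then so is $S^{\triangle s}$. Indeed, for open $S$ we have $S^{\triangle s}=\pi[S\cap(X\times[s])]$. For $S=\bigcup_i(T\setminus S_i)$, the Baire property gives
\[S^{\triangle s}=\bigcup_i\bigcup_{s'\supseteq s}\bigl(O^{s'}\setminus S_i^{\triangle s'}\bigr),\]
and induction applies.

Take a decomposition of $f\circ\pi$ in which every piece is $\Pi^0_\alpha$ for some $\alpha<\beta$. For each piece $D$ and each $s$, put $D(s)=O^s\setminus(T\setminus D)^{\triangle s}$. This is a $\Sigma^0_\beta$-set. It consists of those $x$ for which $T_x\cap[s]$ is non-empty and $D_x$ is comeager in it. By the Baire Category Theorem in the fibres, the sets $D(s)$ cover $X$.

Let $f\circ\pi$ be $\Sigma^0_\gamma$-measurable on $D$, and let $V\subseteq Y$ be open. Choose a $\Sigma^0_\gamma$-set $S\subseteq T$ that agrees with $(f\circ\pi)^{-1}(V)$ on $D$. Then $S_x$ contains $D_x$ if $f(x)\in V$, and is disjoint from $D_x$ otherwise. Hence $D(s)\cap f^{-1}(V)=D(s)\cap S^{\triangle s}$, and $f$ is $\Sigma^0_\gamma$-measurable on $D(s)$.
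\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{theo:full}]
Lemmas \ref{lem:up} and \ref{lem:down} show that (1) implies (2). Conversely, by induction on $\nu$, preimages of $\Sigma^0_{1+\nu}$-sets under a $\Sigma^0_\gamma$-measurable map are $\Sigma^0_{\gamma+\nu}$. So under (2), the preimage of a $\Sigma^0_{1+\eta}$-set meets each $D_i$ in a $\Sigma^0_\beta$-subset of $\bX$, and is therefore $\Sigma^0_\beta$.
\end{proof}

As Jayne and Rogers already observed at the first level (see the discussion in \cite{pdb}), the hypothesis on $\bX$ cannot simply be dropped. Under Martin's axiom and $\neg$CH, every subset of a set $X\subseteq\mathbb R$ of size $\aleph_1$ is relatively $\Sigma^0_2$. The identity from $X$ to its discrete copy then has only $\Sigma^0_2$ preimages, but none of its restrictions to uncountable sets is continuous.

\end{document}
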